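# The Korteweg–de Vries equation with a wavemaker is globally null controllable in uniform time, but not in small time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear KdV equation on a finite interval, controlled only through its Dirichlet value at the left end. Small states can be brought to rest in any given time. We show that this fails for large states, whatever the size of the control. The time needed to bring every state to rest is positive and finite, and it is of order $L^3$ on short intervals. For the $L^2$ ball of small radius $r$, the time needed is exactly of order $(\log r)^{-2}$. The lower bounds come from a nonlinear global relation that contains neither the control nor any unknown boundary value.

## 1 Introduction

Long waves generated by a wavemaker at the left end of a channel are modelled by

$$q_t+q_x+q_{xxx}+qq_x=0,\quad 0<x<L,\qquad q(0,t)=h(t),\quad q(L,t)=q_x(L,t)=0. \tag{1.1}$$

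The linear part of this problem is the third order example of Fokas and Pelloni [7]. They write the equation as a family of conservation laws and integrate it to obtain a *global relation*. They then use the freedom in the spectral parameter to eliminate the unknown boundary values. We apply this idea to a question that is not considered in [7], namely the control of the nonlinear equation.

### Notations

(i) We put $y=L-x$ and $u(y,t)=q(L-y,t)$, so that

$$u_t=u_y+u_{yyy}+uu_y,\qquad u(0,t)=u_y(0,t)=0,\quad u(L,t)=h(t). \tag{1.2}$$

We call $y=0$ the *wall*. States and controls are real valued.

(ii) $\|\cdot\|$ is the norm of $L^2=L^2(0,L)$, and unmarked integrals are over $0<y<L$. We set

$$X_T=C([0,T];L^2)\cap L^2(0,T;H^1),\qquad V=\{\chi\in H^2:\ \chi(0)=\chi(L)=\chi'(L)=0\}.$$

(iii) For $u\in L^2$, $S=S[u]\in H^2$ denotes the solution of

$$S''+\Big(\frac14+\frac u6\Big)S=0,\qquad S(0)=0,\quad S'(0)=1. \tag{1.3}$$

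In particular $S_0:=S[0]=2\sin(y/2)$.

(iv) $c$ and $C$ denote positive constants which, unless otherwise stated, depend only on $L$.

### Statement of the problem and assumptions

A *trajectory* is a function $u\in X_T$ such that $u(0,t)=0$ for almost every $t$ and

$$\frac{d}{dt}\int u\chi=\int\Big(u_y\chi_{yy}-\big(u+\tfrac12u^2\big)\chi_y\Big)\qquad\text{for all }\chi\in V. \tag{1.4}$$

Its control is $h=u(L,\cdot)\in L^2(0,T)$, on which we impose no bound. The initial state and the control determine the trajectory (Appendix A).

For $0<r\le\infty$, let $T(r)$ be the infimum of the times $T$ such that every $u_0\in L^2$ with $\|u_0\|\le r$ starts a trajectory with $u(\cdot,T)=0$. The function $T(r)$ is nondecreasing. We ask two questions.

**(i)** *Is $T(\infty)=0$? That is, is (1.1) globally null controllable in small time?*

**(ii)** *Is $T(\infty)$ finite?*

The local theory is well developed. Rosier [19] and Glass and Guerrero [8] proved local null controllability in any time, so that $T(r)\to0$ as $r\to0$. Xiang [20] obtained local stabilisation in small time by feedback.

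Less is known about large states. Rosier [19] showed that a left control cannot *create* certain large waves, but this does not decide whether it can *destroy* them. Chapouly [2] proved global controllability in small time using two boundary controls and an additional spatially uniform force. Waiting does not help, because (1.1) with $h=0$ has nonzero stationary solutions [4], and the decay results of [15, 16] concern small data.

For the viscous Burgers equation, positive lower bounds on the control time are due to Fernández-Cara and Guerrero [5] and to Guerrero and Imanuvilov [9]; see also [3]. These use comparison principles or the Hopf–Cole transformation, which are not available here. To our knowledge both questions have remained open for (1.1).

**Theorem.** *Let $L>0$ and*

$$T_0(L)=\int_0^L\Big(1-\frac yL\Big)^4\sin^2\frac y2\,dy .$$

**(a)** *For every $r>0$ we have $T(r)\ge T_0(L)-\frac{3L^{3/2}}{10\,r}$. In particular $T(\infty)\ge T_0(L)>0$.*

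**(b)** *For all sufficiently small $r$,*

$$\frac{c}{\log^2(1/r)}\le T(r)\le\frac{C}{\log^2(1/r)}.$$

*In particular $T(r)>0$ for every $r>0$.*

**(c)** *$T(\infty)<\infty$. Moreover, there are absolute constants $L_0$ and $C$ such that $T(\infty)\le CL^3$ for $L\le L_0$.*

Note that $T_0(L)\sim L^3/420$ as $L\to0$, and $T_0(L)\sim L/10$ as $L\to\infty$. The upper bound in (b) is a quantitative form of the known local results, and we include it to show that the lower bound is sharp.

### The method

*(a) A conservation law.* The Lax pair of (1.2) gives a family of conservation laws whose densities are squared eigenfunctions. The flux at the wall generally depends on the unknown value $u_{yy}(0,t)$. For one value of the spectral parameter, and for the eigenfunction (1.3), this flux is the constant $4$.

*(b) The global relation.* We integrate that law against a weight which vanishes at the wavemaker. The resulting identity contains neither $u_{yy}(0,t)$ nor $h$.

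*(c) Its analysis.* For a suitable decreasing weight, the interior terms have a sign. Thus the weighted integral of $S^2$ can grow only at the rate at which the wall supplies it. A large initial state makes $S^2$ small, whereas at rest $S^2=S_0^2$, so a positive time is required. For small states we use a weight built from the Airy function.

*(d) The controls.* Negative constant controls bring all states into a fixed ball in bounded time. A compactness argument and local controllability complete the proof.

Global relations for Lax pairs originate in the work of Fokas [6], and the weighted estimates are in the spirit of Kato [11]. The new point is step (a), together with its use as an obstruction to control.

## 2 The elements of the method

### The conservation law

Let $\psi''+(\lambda+u/6)\psi=0$, with $u$ smooth, and put

$$B\psi=\Big(\frac u3+1-4\lambda\Big)\psi'-\frac{u'}6\psi .$$

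Direct differentiation gives Lax's identity [12]:

$$\Big(\partial^2+\lambda+\frac u6\Big)B\psi=-\frac16\,(u'+u'''+uu')\,\psi. \tag{2.1}$$

If $u(0)=u'(0)=0$, then at the wall

$$B\psi=(1-4\lambda)\psi',\qquad (B\psi)'=-\Big((1-4\lambda)\lambda+\frac{u''}{6}\Big)\psi .$$

The unknown value $u''(0)$ multiplies $\psi(0)$, and the evolution $\psi_t=B\psi$ preserves the condition $\psi(0)=0$ precisely when $\lambda=1/4$. This is the reason for the choice (1.3).

For $\lambda=1/4$ and $\psi=S$, both $BS$ and $(BS)'$ vanish at the wall. By (2.1) and uniqueness for the initial value problem, $BS$ is therefore the derivative of $u\mapsto S[u]$ in the direction $u'+u'''+uu'$. Using $uS=-6S''-\frac32S$, we find

$$2S\,BS=-J',\qquad J=6S'^2-(S^2)''+\tfrac12S^2,\qquad J(0)=4. \tag{2.2}$$

Thus $(S^2)_t+J_y=0$ along smooth solutions.

### The global relation

**Proposition 1.** *Let $u$ be a trajectory and $S=S[u(\cdot,t)]$. Let $\varphi$ be smooth on $[0,L]\times[0,T]$, with $\varphi=\varphi_y=\varphi_{yy}=0$ at $y=L$. Then*

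$$\frac d{dt}\int\varphi S^2=4\varphi(0,t)+\int\Big(\big(\varphi_t-\varphi_{yyy}+\tfrac12\varphi_y\big)S^2+6\varphi_yS_y^2\Big). \tag{2.3}$$

*Proof.* For fixed $t$ put $F(u)=\int\varphi S[u]^2$, and let $G$ solve

$$G''+\Big(\frac14+\frac u6\Big)G=\varphi S,\qquad G(L)=G'(L)=0 .$$

The variation of $S$ in a direction $v$ satisfies $\delta S''+(\frac14+\frac u6)\delta S=-vS/6$, with zero Cauchy data at the wall. Two integrations by parts give

$$DF(u)v=\int\chi v,\qquad \chi=-\tfrac13GS .$$

Since $S(0)=0$, the function $\chi$ belongs to $V$. The Volterra equations for $S$ and $G$ show that $(u,t)\mapsto\chi$ is continuous from $L^2\times[0,T]$ to $V$.

By (1.4), $u_t\in L^2(0,T;V')$. We mollify $u$ in time, apply the chain rule and pass to the limit. This yields

$$\frac d{dt}\int\varphi S^2=\int\varphi_tS^2+\int\Big(u_y\chi_{yy}-\big(u+\tfrac12u^2\big)\chi_y\Big). \tag{2.4}$$

If $u$ is a smooth function of $y$ with $u(0)=u'(0)=0$, the last integral equals $DF(u)(u'+u'''+uu')$. By (2.2), this is

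$$-\int\varphi J'=4\varphi(0,t)+\int\Big(\big(\tfrac12\varphi_y-\varphi_{yyy}\big)S^2+6\varphi_yS_y^2\Big).$$

Both the last integral in (2.4) and this expression are continuous in $u\in H^1$. Such smooth functions are dense in $\{u\in H^1:u(0)=0\}$. Hence the two expressions agree for almost every $t$ along the trajectory. ∎

## 3 The lower bounds

### Large states

We take $\varphi=(1-y/L)^4$ and write $d=L-y$. Since $S(0)=0$,

$$\int d\,S^2=\int d^2SS_y\le\Big(\int d\,S^2\Big)^{1/2}\Big(\int d^3S_y^2\Big)^{1/2}.$$

Therefore

$$\int\big(-\varphi_{yyy}S^2+6\varphi_yS_y^2\big)=\frac{24}{L^4}\int\big(d\,S^2-d^3S_y^2\big)\le0 .$$

Also $\varphi_y\le0$. Hence (2.3) shows that *every* trajectory satisfies

$$\int\Big(1-\frac yL\Big)^4S[u(\cdot,t)]^2\le\int\Big(1-\frac yL\Big)^4S[u_0]^2+4t. \tag{3.1}$$

Let $u_0$ be the constant $a=r/\sqrt L$, so that $\|u_0\|=r$. Then

$$S[u_0]=\frac{\sin\omega y}{\omega},\qquad\omega^2=\frac14+\frac a6, \tag{3.2}$$

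and $S[u_0]^2\le6/a$. If $u(\cdot,T)=0$, then (3.1) gives

$$4T_0(L)\le\frac{6L}{5a}+4T .$$

This proves part (a).

### Small states

The weight above loses a fixed amount, so it does not detect small data. We need a weight for which the estimate is exact to first order at $u=0$.

Let $\ell=\min(1,L/2)$. On $(0,\ell]$ we define

$$p=\frac{S_0'}{S_0}=\frac12\cot\frac y2,\qquad N=S_0^{-2}.$$

These functions satisfy $p'=-N$, $N'=-2pN$ and $p^2=N-\frac14$.

Suppose that $\varphi_y\le0$ and that $\varphi$ vanishes for $y\ge\ell$. We have

$$S_y^2=(S_y-pS)^2+p\,(S^2)_y-p^2S^2 .$$

We insert this into (2.3), discard the square and integrate by parts. There is no boundary term, since $pS^2=O(y)$. The result is

$$\frac d{dt}\int\varphi S^2\le4\varphi(0,t)+\int(M\varphi)S^2,\qquad M\varphi=\varphi_t-\varphi_{yyy}-6p\varphi_{yy}+2\varphi_y .$$

Equality holds for the trajectory $u=0$, for which the discarded square vanishes. Subtracting this equality gives

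$$\frac d{dt}\int\varphi\,(S^2-S_0^2)\le\int(M\varphi)(S^2-S_0^2). \tag{3.3}$$

**Lemma 2.** *For all sufficiently small $T$ there is a smooth function $\Phi$ on $[0,\ell]\times[0,T]$ with the following properties:*

1. *$M\Phi=0$, $\Phi>0$ and $\Phi_y<0$;*
2. *$\Phi(y,0)\ge cT^{-7/3}$ for $0\le y\le T^{1/3}$;*
3. *$|\Phi|+|\Phi_y|+|\Phi_{yy}|\le Ce^{-c/\sqrt T}$ for $\ell/2\le y\le\ell$.*

*Proof.* The relations between $p$ and $N$ give the two identities

$$M(N\Psi)=N\big(\Psi_t-\Psi_{yyy}-\Psi_y+6(N\Psi)_y\big),$$

$$(\partial^3+\partial-6N\partial)(\partial-2p)=(\partial-2p)(\partial^3+\partial).$$

Consequently, if $\chi_t=\chi_{yyy}+\chi_y$, then

$$\Phi=N\,(\chi_y-2p\chi)_y$$

satisfies $M\Phi=0$.

Put $\tau=2T-t\in[T,2T]$ and

$$K=(3\tau)^{-1/3}\operatorname{Ai}(\zeta),\qquad\zeta=\frac{y-\tau}{(3\tau)^{1/3}} .$$

Then $K_t=K_{yyy}+K_y$ and $3\tau K_{yy}=(y-\tau)K$. We choose $\chi=3K_{yy}+K=yK/\tau$. With $\gamma(y)=y\cot(y/2)=2-y^2/6+O(y^4)$, we find

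$$\Phi=\frac{y^2N}{3\tau^2}\Big(K+\tau\,(a_1K+a_2K_y)\Big),\qquad a_1=-\frac{y+3\gamma'}{y^2},\quad a_2=\frac{3(2-\gamma)}{y^2}. \tag{3.4}$$

The functions $a_1$, $a_2$ and $y^2N$ are smooth on $[0,1]$, and $y^2N$ is positive there.

For small $T$ we have $-\frac12\le\zeta\le(3\tau)^{-1/3}$. On $[-\frac12,\infty)$ the functions $\operatorname{Ai}$ and $-\operatorname{Ai}'$ are positive, and $-\operatorname{Ai}'/\operatorname{Ai}\sim\sqrt\zeta$ at infinity. Hence $\mu=-K_y/K$ satisfies

$$c\,\tau^{-1/3}\le\mu\le C\tau^{-1/2}.$$

Since also $|K_{yy}|\le CK/\tau$, formula (3.4) gives

$$\Phi=\frac{y^2NK}{3\tau^2}\big(1+O(\sqrt\tau)\big),\qquad\Phi_y=\frac{y^2NK}{3\tau^2}\big(-\mu+O(1)\big).$$

This proves properties 1 and 2. Property 3 follows from (3.4), because $\operatorname{Ai}$ and its derivatives decay like $\exp(-\frac23\zeta^{3/2})$ up to powers of $\zeta$. ∎

Let $\theta(y)$ be smooth and nonincreasing, equal to $1$ on $[0,\ell/2]$ and to $0$ for $y\ge\ell$. We take $\varphi=\theta\Phi$. Then $\varphi\ge0$ and $\varphi_y\le0$. Moreover $M\varphi$ is supported in $[\ell/2,\ell]$, where it is bounded by $Ce^{-c/\sqrt T}$.

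Suppose that the constant state $a=r/\sqrt L\le1$ is brought to rest at a small time $T$. By (3.1) and (3.2), $\int_0^\ell S^2\,dy\le C$ on $[0,T]$, whatever the control. Integrating (3.3) in time therefore gives

$$\int\varphi(y,0)\big(S_0^2-S[u_0]^2\big)\le Ce^{-c/\sqrt T}.$$

By (3.2), $S_0^2-S[u_0]^2\ge c\,a\,y^4$ on $[0,\ell]$. By property 2, the left side is then at least $c\,a\,T^{-7/3}T^{5/3}\ge c\,r$. Thus $r\le Ce^{-c/\sqrt T}$, which is the lower bound in (b).

## 4 The construction of the controls

### Small states

A *linear trajectory* is defined by omitting $\frac12u^2$ from (1.4). The following lemma is proved in Appendix B.

**Lemma 3.** *For $0<T\le1$ and $z_0\in L^2$ there is a linear trajectory $z$ from $z_0$ to $0$ such that $\|z\|_{X_T}\le e^{C_0/\sqrt T}\|z_0\|$, where $C_0=C_0(L)$.*

We pass to the nonlinear equation by a standard time iteration [13, 14]. On a time interval of length $\tau\le1$, let $z$ be given by Lemma 3, and put $\eta=e^{C_0/\sqrt\tau}\|z_0\|$. We seek $u=z+v$, where $v$ has zero initial and boundary data and is driven by the source $uu_y$. By (A1) and (A2), if $\eta$ is below a fixed threshold, then a contraction argument gives such a $v$ with $\|v\|_{X_\tau}\le C_1\eta^2$. Hence

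$$\|u(\cdot,\tau)\|\le C_1e^{2C_0/\sqrt\tau}\|z_0\|^2 .$$

We repeat this on consecutive intervals of lengths $\tau_j=2^{-j}T$, $j\ge1$. Let $\Lambda=\Lambda(L)$ be large. Since $2>\sqrt2$, a state of norm at most $e^{-\Lambda/\sqrt{\tau_j}}$ at the start of the $j$-th interval has norm at most $e^{-\Lambda/\sqrt{\tau_{j+1}}}$ at its end. The norms of the pieces are summable, so they form a trajectory which vanishes at time $T$. We have shown that

$$T\big(e^{-\Lambda\sqrt{2/T}}\big)\le T,\qquad0<T\le1. \tag{4.1}$$

This completes the proof of (b).

### Large states

We use constant controls $h=-A$, for which trajectories exist globally (Appendix A). The function $w=u+Ay/L$ vanishes at both ends, and $w_y(0,t)=A/L$. The energy identity in (A1) becomes

$$\frac d{dt}\|w\|^2=\frac{A^2}{L^2}-w_y(L,t)^2-\frac AL\|w\|^2-\frac{2A}L\int\Big(1-\frac{Ay}L\Big)w. \tag{4.2}$$

For $A>0$ the last term is at most $\frac A{2L}\|w\|^2+2A(1+A)^2$. Hence

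$$\|w(\cdot,t)\|^2\le e^{-At/2L}\|w(\cdot,0)\|^2+4L(1+A)^2+\frac{2A}L. \tag{4.3}$$

*Step 1: entering a fixed ball.* Put $R_0=20\sqrt L\max(1,2/L^2)$, and suppose that $\|u_0\|\le R$ with $R\ge R_0$. We choose $A=R/(20\sqrt L)$ and apply this control for the time $10L/A=200L^{3/2}/R$. The last two terms of (4.3) sum to at most $17R^2/400$, and $\|Ay/L\|\le R/30$. It follows that the final state has norm at most $R/2$.

We apply this with $R=2^nR_0,\dots,2R_0$ in turn. Every state then enters the ball of radius $R_0$ in a time not exceeding

$$200L^{3/2}/R_0=\min(10L,5L^3).$$

*Step 2: entering a compact set.* With $h=0$ the norm does not increase, and bounded sets of data give bounded sets of trajectories in $X_1$. So within one further unit of time the state lies in a fixed closed ball $\mathcal K$ of $H^1$. This ball is compact in $L^2$.

*Step 3: approaching rest.* We claim that every state can be brought arbitrarily close to $0$ by piecewise constant controls. The argument is of the Jurdjevic–Quinn type [10].

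Let $m$ be the infimum of the norms of the states reachable from $u_0$ by such controls. As in Step 2, we can choose a minimising sequence that is bounded in $H^1$. A subsequence converges in $L^2$ to some $u_*$ with $\|u_*\|=m$.

Let $u^A$ be the trajectory from $u_*$ with control $-A$, and put $u=u^0$. Continuous dependence on the data gives $\|u^A(\cdot,t)\|\ge m$ for all $A\in\mathbb R$ and $t\ge0$. For $A=0$, identity (4.2) then shows that $u_y(L,t)=0$.

Next we discard the term $-w_y(L,t)^2$ from (4.2), integrate in time and let $A\to0$. Since $u^A\to u$ in $X_t$, we obtain

$$0\le\|u^A(\cdot,t)\|^2-m^2\le-\frac{2A}L\Big(\int y\,\big(u(\cdot,t)-u_*\big)+\int_0^t\!\!\int\big(u+\tfrac12u^2\big)\Big)+o(|A|).$$

As $A$ may have either sign, the expression in parentheses vanishes. This says that (1.4) holds for $\chi=y$. By (A1) and $u_y(L,t)=0$, it also holds for every $\chi\in H^2$ that vanishes at both ends. Hence it holds for every $\chi\in H^2$ with $\chi(0)=0$.

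The extension of $u$ by zero to $(0,L+1)$ is therefore a trajectory on that interval with zero control. Its norm is constant, so its derivative vanishes at $y=L+1$. By (A3) it is identically zero. Thus $m=0$, as claimed.

*Step 4: uniformity.* By (4.1) there is an open ball about $0$ whose states can be brought to rest in unit time. By Step 3, each point of $\mathcal K$ is sent into this ball by some piecewise constant control. The same control works for a neighbourhood of that point. Finitely many such neighbourhoods cover $\mathcal K$, so $T(\infty)<\infty$.

*Short intervals.* Let $L\le1$. The change of scale $y=L\tilde y$, $t=L^3\tilde t$, $u=L^{-2}\tilde u$ maps (1.2) to the unit interval and replaces the coefficient of $u_y$ by $L^2$. The constants in (A1), (A2) and Lemma 3 are uniform for this coefficient in $(0,1]$. So there is an absolute $\delta>0$ such that all states of norm at most $\delta L^{-3/2}$ can be brought to rest in time $L^3$.

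After Step 1, the norm is at most $40L^{-3/2}$. We now apply (4.3) with $A=\varepsilon L^{-2}$, $0<\varepsilon<1$, for the time $2L^3\varepsilon^{-1}\log(1/\varepsilon)$. This gives

$$\|u\|\le C(\sqrt\varepsilon+L^2)L^{-3/2}$$

with an absolute constant $C$. Choosing $\varepsilon$ and $L_0$ small completes the proof of (c).

## 5 Conclusions

A wavemaker can bring every state to rest within a time that does not depend on the state. This time cannot be arbitrarily short, even for states in a small fixed ball. We end with three remarks.

**(1)** Approximate null controllability also fails for $T<T_0(L)$. Indeed, (3.1) and the continuity of $u\mapsto S[u]$ give an $\varepsilon>0$ such that $\|u(\cdot,T)\|\ge\varepsilon$ for all sufficiently large constant data and all controls.

**(2)** The lower bounds use the equation only near the wall. They therefore apply to arbitrary distributed controls supported in $x\le l<L$, with $L$ replaced by $L-l$. In particular, the local result of [1] cannot be made global in small time. The same is true of the feedback result of [20].

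**(3)** We have not found the exact value of $T(\infty)$. Since Step 4 uses compactness, we also have no explicit upper bound for large $L$.

## Appendix

### A. Standard facts

**(A1)** (Rosier [18].) Let $z_0\in L^2$, $g\in\mathbb R$ and $f\in L^1(0,T;L^2)$, with $T\le1$. The problem

$$z_t=z_y+z_{yyy}+f,\qquad z(0,t)=z(L,t)=0,\quad z_y(0,t)=g,\quad z(\cdot,0)=z_0$$

has a unique weak solution in $X_T$. It has a trace $z_y(L,\cdot)$, and

$$\|z\|_{X_T}+\|z_y(L,\cdot)\|_{L^2(0,T)}\le C\big(\|z_0\|+|g|+\|f\|_{L^1L^2}\big).$$

This estimate comes from the multipliers $z$ and $(L-y)z$, so it is uniform when the coefficient of $z_y$ ranges over $[0,1]$. By density of regular solutions,

$$\frac d{dt}\|z\|^2=g^2-z_y(L,t)^2+2\int fz,$$

and, for $\chi\in H^2$ vanishing at both ends,

$$\frac d{dt}\int z\chi=\int(z_y\chi_{yy}-z\chi_y+f\chi)+g\chi'(0)-z_y(L,t)\chi'(L).$$

**(A2)** The inequality $\|u\|_\infty^2\le C\|u\|\,\|u\|_{H^1}$ gives

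$$\|(uv)_y\|_{L^1(0,T;L^2)}\le CT^{1/4}\|u\|_{X_T}\|v\|_{X_T}.$$

Applying (A1) and (A2) to a difference shows that a trajectory is determined by its initial state and its control. For a constant control $-A$, they give local existence by contraction, with locally Lipschitz dependence on $(u_0,A)$. Identity (4.2) extends these conclusions to all finite times.

**(A3)** (Pazoto [17].) Let $u$ be a trajectory on some interval, with zero control, whose derivative vanishes at the controlled end. If $u=0$ on $I\times(0,T)$ for a nonempty open subinterval $I$, then $u\equiv0$.

### B. Proof of Lemma 3

We combine a contour representation of the kind used in [7] with the flatness method of [21]. The exponent $T^{-1/2}$ agrees with the cost found in [8].

*The half line solution.* The operator $\partial^3+\partial$ on $L^2(0,\infty)$, with domain $\{z\in H^3:z(0)=z'(0)=0\}$, is skew-symmetric. For $s>0$ the equation $\kappa^3+\kappa=s$ has one positive root $\kappa(s)$ and two distinct roots with negative real part. The resolvent equation can thus be solved by correcting the whole line solution with two decaying exponentials. So the operator generates a contraction semigroup.

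Let $z^0$ be the orbit of $z_0$, extended by zero. The multiplier $e^{-y}z^0$ shows that its restriction to $(0,L)$ satisfies $\|z^0\|_{X_1}\le C\|z_0\|$.

Let $Y(y,s)$ solve $Y'''+Y'=sY$, with $Y=Y'=0$ and $Y''=1$ at $y=0$. Then

$$Y=\sum_{j\ge0}s^jY_j(y),\qquad Y_0=1-\cos y,\qquad Y_j=Y_0*Y_{j-1},$$

where $*$ is convolution over $(0,y)$. Since $0\le Y_0\le y^2/2$, we have $|Y_j^{(i)}|\le C^{j+1}/(3j)!$ on $[0,L]$ for $i\le3$. In particular $|Y|\le Ce^{C|s|^{1/3}}$.

Let $Z(y,s)$ be the Laplace transform of $z^0$ in time. Multiplying its equation by $e^{-\kappa y}$ and integrating gives the linear global relation

$$Z_{yy}(0,s)=\hat z_0(\kappa):=\int e^{-\kappa y}z_0 .$$

Hence

$$Z(\cdot,s)=\hat z_0(\kappa(s))\,Y(\cdot,s)-Y(\cdot,s)*z_0. \tag{B.1}$$

The function $\kappa$ continues analytically to the sector $\Sigma=\{|\arg(s-2)|\le3\pi/4\}$, and $\kappa\sim s^{1/3}$ there. So (B.1) continues to $\Sigma$ as an $L^2(0,L)$-valued function of size $O(e^{C|s|^{1/3}})$, and $|\hat z_0(\kappa)|\le C\|z_0\|$ on $\Sigma$.

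Fix $t>0$. The function $e^{st}Z$ is bounded on the line $\operatorname{Re}s=2$ and on $\partial\Sigma$. By the Phragmén–Lindelöf principle it is bounded between them. We may therefore move the inversion integral for $s^{-2}Z$ to $\partial\Sigma$, and then differentiate twice in $t$. The last term of (B.1) is entire of order at most $1/3$, so it contributes nothing. We obtain

$$z^0(y,t)=\sum_jY_j(y)\,b^{(j)}(t),\qquad b(t)=\frac1{2\pi i}\int_{\partial\Sigma}e^{st}\hat z_0(\kappa(s))\,ds,$$

where $|b^{(j)}(t)|\le C^{j+1}j!\,t^{-j-1}\|z_0\|$ for $0<t\le1$.

*The cutoff.* Put $\nu=T^{-1/2}\ge1$. Let $\beta(s)=\exp(-\nu/(s(1-s)))$ on $(0,1)$, extended by zero. Cauchy's inequalities on discs of radius $\frac12\min(s,1-s)$ give $|\beta^{(j)}|\le(C/\nu)^j j!^2$. Also $\int_0^1\beta\ge e^{-6\nu}$. The function

$$\vartheta(t)=\int_{3t/T-1}^\infty\beta\,ds\Big/\int_0^1\beta\,ds$$

equals $1$ for $t\le T/3$ and $0$ for $t\ge2T/3$. It satisfies $|\vartheta^{(j)}|\le e^{C\nu}(C\nu)^j j!^2$.

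Since $\nu^j\le j!\,e^\nu$, the same bound, multiplied by $\|z_0\|$, holds for $b^{(j)}$ on $[T/3,T]$. By Leibniz's rule it holds for $(\vartheta b)^{(j)}$ as well.

We define $z=z^0$ for $t\le T/3$, and $z=\sum_jY_j\,(\vartheta b)^{(j)}$ for $t\ge T/3$. Because $j!^3\le(3j)!$, this series and its first three $y$-derivatives are bounded by $e^{C\nu}\|z_0\|$. The relations $Y_0'''+Y_0'=0$ and $Y_j'''+Y_j'=Y_{j-1}$ show that $z$ solves the linear equation. It satisfies the conditions at the wall and vanishes at $t=T$.

If the coefficient of $z_y$ is $\alpha\in(0,1]$, the proof applies with $\kappa^3+\alpha\kappa=s$ and $Y_0=(1-\cos\sqrt\alpha\,y)/\alpha$, and all the bounds are uniform in $\alpha$. ∎
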